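\documentclass[12pt]{amsart}

\usepackage{amsmath, amsfonts, amssymb, amsthm, mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathscr G}}
\newcommand{\V}{{\mathscr V}}
\renewcommand{\L}{{\mathscr L}}
\renewcommand{\O}{{\mathscr O}}
\renewcommand{\phi}{\varphi}
\newcommand{\ga}{{\mathfrak a}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Imag}{Im}

\title[Quadric bundles and the $u$-invariant]{An Oka principle for quadric bundles and \\ the $u$-invariant of power series fields}
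\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We prove that the fraction fields of the rings of convergent and of formal complex power series in $n$ variables have finite $u$-invariant for every $n$: each quadratic form in at least $(4n+4)^3\,8^n$ variables has a nontrivial zero.  The same bound holds for the field of meromorphic functions on a connected Stein compact set in a normal complex space of dimension $n$, and there is a similar bound for finitely generated extensions.  The proof uses an Oka principle for bundles of affine quadrics to produce transcendental zeros on the affine charts of a blow-up, and converts them into an algebraic zero.  We also obtain a bound for noetherian henselian domains of any dimension in terms of their residue fields.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}  \label{sec:introduction}

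\noindent
Let $F$ be a field of characteristic different from $2$.  A quadratic form over $F$ is isotropic if it has a nontrivial zero, and the \textit{$u$-invariant} $u(F)$ is the supremum of the dimensions of the anisotropic forms.  If $F$ has transcendence degree $n$ over $\C$, then $u(F)\leq 2^n$ by the theorem of Tsen and Lang \cite{Lang}.  The proof is a count of coefficients.  To find a polynomial zero of large degree is to solve a finite system of homogeneous equations with more unknowns than equations.

No such count is available for power series.  Let $\C((x_1,\ldots,x_n))$ denote the fraction field of $\C[[x_1,\ldots,x_n]]$.  Its $u$-invariant is at least $2^n$, and equality is expected.  This is classical for $n=1$ and was proved for $n=2$ by Choi, Dai, Lam, and Reznick in 1982 \cite{CDLR}.  For $n\geq 3$, to our knowledge, it has remained open whether the $u$-invariant is even finite, both for formal and for convergent series.  \textbf{The first aim of this paper} is to show that it is.  The argument is complex-analytic, and it treats convergent series as a special case of holomorphic functions near a compact set.  \textbf{The second aim} is to extract from it an algebraic argument that works for other residue fields.

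A compact subset $K$ of a complex space is called Stein if it has a basis of Stein open neighbourhoods.  We write $\O(K)$ for the ring of germs of holomorphic functions along $K$.  When $K$ is connected and the space is normal, $\O(K)$ is a domain, and its fraction field is the field of germs of meromorphic functions along $K$.  Here is the main result.

\begin{theorem}   \label{thm:main}
Let $A$ be one of the following rings.
\begin{enumerate}
\item[(a)]  The ring $\O(K)$, where $K$ is a connected Stein compact set in a normal complex space of dimension $n$.
\item[(b)]  A noetherian henselian local domain of dimension $n$ with residue field $\C$.
\end{enumerate}
Let $F$ be a finitely generated extension of $\Frac A$ of transcendence degree $m$, and let $d=n+m$.  Then
\[ u(F)<(4d+4)^3\,8^d. \]
\end{theorem}

We record three consequences.  The first answers the question above.

\begin{corollary}   \label{cor:series}
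If $F$ is a finite extension of the fraction field of $\C[[x_1,\ldots,x_n]]$ or of $\C\{x_1,\ldots,x_n\}$, then $u(F)<(4n+4)^3\,8^n$.
\end{corollary}

The bound is simply exponential, as is the lower bound $2^n$, but we do not determine the exact value.

The second concerns the period-index problem.  By Merkurjev's theorem, every element of order $2$ in the Brauer group of $F$ is the Clifford invariant of an anisotropic form of even dimension and trivial discriminant.  For a form of dimension $2l$, this invariant is a sum of $l-1$ classes of quaternion algebras \cite[Chapter V]{Lam}.

\begin{corollary}   \label{cor:brauer}
With $F$ as in Theorem \ref{thm:main}, the index of a central simple $F$-algebra of period $2$ is bounded by a constant depending only on $d$.
\end{corollary}

The third concerns formally real fields.  For these, one considers only the forms that are torsion in the Witt group.  Elman and Lam \cite{Elman-Lam} bounded the dimension of an anisotropic torsion form over $F$ in terms of $u(F(\sqrt{-1}))$.  A compact real-analytic manifold is a Stein compact set in its complexification, so we obtain the following.

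\begin{corollary}   \label{cor:real}
Let $F$ be $\R((x_1,\ldots,x_n))$ or the field of meromorphic functions on a compact connected real-analytic manifold of dimension $n$.  The dimension of an anisotropic torsion form over $F$ is bounded by a constant depending only on $n$.
\end{corollary}

Earlier bounds for the $u$-invariant of such fields concern base rings of dimension at most $2$.  Two-dimensional henselian local domains were treated by Colliot-Th\'el\`ene, Ojanguren, and Parimala \cite{CTOP}, and the fields $k((x,y))$ by Hu \cite{Hu}.  For function fields of curves over complete valued fields, see the work of Parimala and Suresh \cite{Parimala-Suresh}, Harbater, Hartmann, and Krashen \cite{HHK}, and Mehmeti \cite{Mehmeti}.  Leep \cite{Leep} dealt with function fields of any dimension over $p$-adic fields.  Benoist's period-index theorem \cite{Benoist-surface} gives $u\leq 4$ for meromorphic functions on a Stein surface.

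In arbitrary dimension, the closest results are due to Benoist.  He bounded the length of sums of squares over henselian local domains \cite{Benoist-henselian}, and he proved that in case (a) the field $\Frac A$ has cohomological dimension $n$ \cite{Benoist-compacta}.  Cohomological dimension controls Pfister forms, but it does not control arbitrary forms: Merkurjev \cite{Merkurjev} constructed fields of cohomological dimension $2$ with arbitrarily large $u$-invariant.  Oka theory has also been used by Benoist to compute the \'etale cohomology of Stein algebras \cite{Benoist-algebras}.

Our starting point is the method by which Kutzschebauch, L\'arusson, and Schwarz \cite{KLS} proved their Oka principle for bundles of homogeneous spaces, extending a theorem of Ramspott \cite{Ramspott}.  A bundle of groups acts transitively on the fibres, local sections are compared by lifting them to the bundle of groups, and the resulting cocycle is split.  We apply this to the affine quadrics $q=1$, acted upon by the isometries of $q$.  We need no equivariance, but we must allow $q$ to degenerate.

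The Oka principle does not apply directly, because the coefficients of a form may have common zeros.  We remove these by blowing up and passing to a subform.  The blow-up is not Stein, so the Oka principle gives zeros only on its affine charts, and these zeros have no reason to be algebraic.  However, their Taylor polynomials of degree $k$ satisfy the equation up to an error $O(r^{-k})$, where $r$ is as large as we please.  We combine a bounded number of them so that the linearised equation can be solved with a loss that grows at a fixed exponential rate.  The contraction principle then gives an exact zero.

Replacing the Oka principle by an algebraic lemma, and the contraction principle by Hensel's lemma, we obtain our second theorem.

\begin{theorem}   \label{thm:henselian}
Let $A$ be a noetherian domain of finite dimension $n$, containing $\tfrac12$ and henselian along an ideal $\ga$.  Let $F$ be a finitely generated extension of $\Frac A$ of transcendence degree $m$, and let $d=n+m$.  Suppose that $u(\kappa)\leq s$ whenever $\kappa$ is a finitely generated extension, of transcendence degree at most $d$, of the residue field of a prime ideal of $A/\ga$.  Then
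\[ u(F)<(4d+4)^2\,8^d\,(s+d+1). \]
\end{theorem}

Section \ref{sec:preliminaries} states the two tools, the Oka principle for quadric bundles (Theorem \ref{thm:oka}) and a general position theorem (Theorem \ref{thm:balanced}), and sets up the equation to be solved.  These theorems and Theorem \ref{thm:main} are proved in Section \ref{sec:proofs}.  Theorem \ref{thm:henselian} is proved in Section \ref{sec:henselian}.

\section{Preliminaries}  \label{sec:preliminaries}

\noindent
All rings are commutative and contain $\tfrac12$.  We denote the diagonal form $\sum a_jx_j^2$ by $\langle a_1,\ldots,a_N\rangle$ and orthogonal sums by $\perp$.  The polar form of $q$ is $q(x,y)=q(x+y)-q(x)-q(y)$.  A form \textit{represents} $c$ over a ring if it takes the value $c$ at a vector with entries in that ring.

The following theorem of Frisch brings case (a) of Theorem \ref{thm:main} within the reach of noetherian algebra.

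\begin{theorem}  \cite[Th\'eor\`eme I.9]{Frisch}, \cite[Section 1]{Benoist-compacta}   \label{thm:frisch}
A connected Stein compact set in a normal complex space of dimension $n$ has a basis of neighbourhoods consisting of connected semianalytic Stein compact sets $L$.  For each such $L$, the ring $\O(L)$ is a noetherian domain.
\end{theorem}

The maximal ideals of $\O(L)$ correspond to the points $z\in L$, and the map from the localisation at $z$ to the ring of germs $\O_z$ is faithfully flat.  Hence $\dim\O(L)\leq n$.

If a ring $A$ is henselian along an ideal $\ga$, then $\ga$ lies in the Jacobson radical, and Hensel's lemma holds in the following form \cite[Chapitre XI]{Raynaud}.  Given $l$ polynomial equations in $l$ unknowns over $A$, every solution over $A/\ga$ at which the Jacobian matrix is invertible lifts to a solution over $A$.

Next comes the Oka principle that we need.

\begin{theorem}   \label{thm:oka}
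Let $X$ be a reduced Stein space of dimension at most $l$, and let $X'$ be a relatively compact Stein open subset.  Let $\lambda_1,\ldots,\lambda_{2l+1}$ be diagonal forms over $\O(X)$ such that, for each $j$, the coefficients of $\lambda_j$ have no common zero.  Then $\lambda_1\perp\cdots\perp\lambda_{2l+1}$ represents $1$ over $\O(X')$.
\end{theorem}

If none of the coefficients has a zero, then the quadrics in question form a locally trivial bundle of homogeneous spaces, to which the results of \cite{Ramspott} and \cite{KLS} apply.  The general case could be derived from Gromov's Oka principle for elliptic submersions \cite{Gromov}.  We give a direct proof by the method of \cite{KLS} in Section~\ref{sec:proofs}.

For the rest of this section, $A$ is a noetherian domain, $F$ is a finitely generated extension of $\Frac A$, and $d$ is an integer with
\[ d\geq \dim A+\trdeg(F/\Frac A). \]
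By the dimension inequality \cite[Theorem 15.5]{Matsumura}, every finitely generated $A$-subalgebra of $F$ has dimension at most $d$.

Let $N>d$ and $a_1,\ldots,a_N\in F^\times$.  Write $A[T]=A[T_1,\ldots,T_N]$, and let $J\subset A[T]$ be the ideal generated by the homogeneous polynomials that vanish at $(a_1,\ldots,a_N)$.  The scheme $Y=\Proj A[T]/J$ is the closure of the $F$-point $[a_1:\cdots:a_N]$ in $\mathbb P_A^{N-1}$, so $\dim Y\leq d$.  We call the form $\langle a_1,\ldots,a_N\rangle$ \textit{balanced} if at most $d$ of the coordinates $T_j$ vanish at any point of $Y$.  Equivalently, there is an integer $\rho\geq 1$ such that
\begin{equation}  \label{eq:balanced}
A[T]_\rho\subset J+(T_j:j\in S)\quad\textrm{for every set $S$ of $d+1$ indices.}
\end{equation}
Here and below, a subscript on a polynomial ring denotes the homogeneous part of that degree.

\begin{theorem}   \label{thm:balanced}
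Let $N>d$.  Every nondegenerate quadratic form over $F$ of dimension $2^{d+1}(d+1)N$ has a balanced subform $\langle a_1,\ldots,a_N\rangle$.
\end{theorem}

This is also proved in Section \ref{sec:proofs}.  It reduces our task to finding zeros of balanced forms, so let us fix such a form, along with $J$ and $\rho$.

Let $\Lambda$ be the set of multi-indices $\gamma=(\gamma_1,\ldots,\gamma_{d+1})$ with $\lvert\gamma\rvert=d+3$.  Then
\[ \lvert\Lambda\rvert=\binom{2d+3}{d}\leq 4^{d+1}. \]
We write $T^\gamma=T_1^{\gamma_1}\cdots T_{d+1}^{\gamma_{d+1}}$.  For each $\gamma\in\Lambda$, choose an index $i(\gamma)$ with $\gamma_{i(\gamma)}\geq 2$.

Let $R$ be an $A$-algebra.  The symbol $\equiv$ will mean congruence modulo $JR[T]$.  If $R$ is a Banach algebra, then the norm of a polynomial is the sum of the norms of its coefficients, and the norm of a vector is the sum of the norms of its entries.  The following division lemma plays the part of the count in the Tsen-Lang theorem.  Similar surjectivity statements are used by Fr\"oberg, Ottaviani, and Shapiro \cite{FOS} for the Waring problem; see also Beraldo \cite{Beraldo}, who applies Tsen's count to linearised equations.

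\begin{lemma}   \label{lem:division}
Let $k>d+\rho$ and $e=(d+2)k$.  There are $R$-linear maps $h_\gamma:R[T]_{2e+1}\to R[T]_{e-k}$, $\gamma\in\Lambda$, defined over $A$, such that
\[ f\equiv\sum_{\gamma\in\Lambda}h_\gamma(f)\,T_{i(\gamma)}T^{k\gamma}\qquad\textrm{for all }f\in R[T]_{2e+1}. \]
If $R$ is a Banach algebra, then $\sum\lVert h_\gamma(f)\rVert\leq C^{2e+1}\lVert f\rVert$, where $C\geq 1$ does not depend on $k$.
\end{lemma}

\begin{proof}
For each monomial $\mu$ of degree $\rho$, use \eqref{eq:balanced} to fix a congruence $\mu\equiv\sum_{i=1}^{d+1}T_i\,g_{\mu,i}$ with $g_{\mu,i}\in A[T]_{\rho-1}$.  It suffices to define $h_\gamma$ on monomials.  Given a monomial of degree $2e+1$, apply one of the fixed congruences to a factor of degree $\rho$.  In each resulting term, set aside the factor $T_i$ and repeat the process with the remaining monomial.  After $2e+2-\rho$ steps, we have an $A$-linear combination of monomials, each divisible by some $T^\beta$ with $\beta=(\beta_1,\ldots,\beta_{d+1})$ and $\lvert\beta\rvert=2e+2-\rho$.  Since $k>d+\rho$,
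\[ \sum_{i=1}^{d+1}\Big\lfloor\frac{\beta_i}{k+1}\Big\rfloor\geq\frac{\lvert\beta\rvert-(d+1)k}{k+1}=\frac{(d+3)k+2-\rho}{k+1}>d+2. \]
Hence $(k+1)\gamma\leq\beta$ for some $\gamma\in\Lambda$, and $T_{i(\gamma)}T^{k\gamma}$ divides $T^\beta$.  Assigning each term to one such $\gamma$ defines the maps $h_\gamma$.  Each step multiplies the sum of the norms of the coefficients by at most $C=\max\{1,\max_\mu\sum_i\lVert g_{\mu,i}\rVert\}$.
\end{proof}

Now suppose that $\{1,\ldots,N\}$ is partitioned into \textit{blocks}, indexed by $\Lambda$, and let $Q=\langle T_1,\ldots,T_N\rangle$.  An \textit{approximate zero} over $R$ of degree $k>d+\rho$ consists, for each $\gamma\in\Lambda$, of vectors $w_\gamma,y_\gamma\in R[T]_k^N$ supported in the block of $\gamma$, and of polynomials $\alpha_\gamma,\beta_\gamma\in R[T]_{2k+1}$, such that
\begin{equation}  \label{eq:approximate}
Q(w_\gamma)\equiv\alpha_\gamma,\qquad Q(w_\gamma,y_\gamma)\equiv T_{i(\gamma)}^{2k+1}+\beta_\gamma.
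\end{equation}
We think of $\alpha_\gamma$ and $\beta_\gamma$ as errors.  With $e=(d+2)k$ and $f\in R[T]_{2e+1}$, put
\[ m_\gamma=T^{k\gamma}/T_{i(\gamma)}^{2k},\qquad w=\sum_\gamma m_\gamma w_\gamma,\qquad y(f)=\sum_\gamma h_\gamma(f)\,y_\gamma. \]
Each $m_\gamma$ is a monomial of degree $e-k$, so the entries of $w$ and $y(f)$ have degree $e$.  Define a polynomial map $\Psi$ from the free module $R[T]_{2e+1}$ to itself by
\[ \Psi(f)=\sum_\gamma m_\gamma^2\alpha_\gamma+\sum_\gamma m_\gamma h_\gamma(f)\beta_\gamma+Q(y(f)). \]
Its derivative at $f$ is given by
\[ \Psi'(f)g=\sum_\gamma m_\gamma h_\gamma(g)\beta_\gamma+Q(y(f),y(g)). \]
We say that the approximate zero is \textit{correctable} if there is $f$ such that $f+\Psi(f)=0$ and $\id+\Psi'(f)$ is invertible.

\begin{proposition}   \label{prp:correctable}
{\rm (a)}  Suppose that there is a correctable approximate zero over $R$, and that $R$ has an $A$-algebra homomorphism to a field $F'\supset F$.  Then $\langle a_1,\ldots,a_N\rangle$ is isotropic over $F'$.

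{\rm (b)}  Suppose that $A$ is henselian along $\ga$ and that there is a correctable approximate zero over $A/\ga$.  Then $\langle a_1,\ldots,a_N\rangle$ is isotropic over $F$.
\end{proposition}

\begin{proof}
Vectors supported in different blocks are orthogonal.  Therefore \eqref{eq:approximate} and Lemma \ref{lem:division} give
\[ Q(w+y(f))\equiv f+\Psi(f),\qquad Q(w+y(f),y(g))\equiv g+\Psi'(f)g \]
for all $f$ and $g$.  For (a), take $f$ as in the definition and set $x=w+y(f)$.  Then $Q(x)\equiv 0$, and $Q(x,y(g))\equiv T_1^{2e+1}$ for a suitable $g$.  The homomorphism $R[T]\to F'$ with $T_j\mapsto a_j$ annihilates $J$.  It takes $x$ to a zero of $\langle a_1,\ldots,a_N\rangle$, which is nontrivial because $a_1\neq 0$.

For (b), lift $w_\gamma$ and $y_\gamma$ to vectors over $A$ supported in the same blocks.  Since $J$ maps onto $J(A/\ga)[T]$ in each degree, we can lift $\alpha_\gamma$ and $\beta_\gamma$ so that \eqref{eq:approximate} still holds.  By Hensel's lemma, the solution of $f+\Psi(f)=0$ lifts to $A$.  The derivative remains invertible because $\ga$ lies in the Jacobson radical.  Now apply (a) with $R=A$.
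\end{proof}

\section{Proofs of the main theorems}  \label{sec:proofs}

\noindent
We first deduce Theorem \ref{thm:main} from Theorems \ref{thm:oka} and \ref{thm:balanced}, and then prove these two theorems.

\subsection{Proof of the finiteness theorem (Theorem \ref{thm:main})}
We use blocks of size $2(4d+1)(d+1)$, so $N=2(4d+1)(d+1)\lvert\Lambda\rvert$.  Since
\[ 2^{d+1}(d+1)N\leq 16(d+1)^2(4d+1)\,8^d<(4d+4)^3\,8^d, \]
it is enough to show that every nondegenerate diagonal form $q$ of dimension $2^{d+1}(d+1)N$ over $F$ is isotropic.

In case (a), we begin by passing to a noetherian subring.  Let $t_1,\ldots,t_m$ be a transcendence basis of $F$ over $\Frac\O(K)$.  Each coefficient of $q$ is a root of a nonzero polynomial over $\O(K)[t_1,\ldots,t_m]$.  Choose a neighbourhood $L$ of $K$ as in Theorem \ref{thm:frisch}, so small that these polynomials are defined over the subring $\O(L)$ of $\O(K)$.  We change notation.  The given field is now called $F'$, the ring $A$ is now $\O(L)$, and $F$ is the subfield of $F'$ generated by $A$, the $t_j$, and the coefficients of $q$.  Then $\dim A+\trdeg(F/\Frac A)\leq d$.

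In both cases, Theorem \ref{thm:balanced} provides a balanced subform $\langle a_1,\ldots,a_N\rangle$ of $q$ over $F$, and we use the notation of Section \ref{sec:preliminaries} for it.

\smallskip\noindent
\textbf{Claim.}  Let $L$ be a nonempty Stein compact set in a reduced complex space of dimension at most $d$, and let $A\to\O(L)$ be a ring homomorphism.  Let $R$ be the Banach algebra of continuous functions on $L$ that are holomorphic in the interior.  Then there is a correctable approximate zero over $R$.
\smallskip

The theorem follows from the claim.  In case (a), $K$ lies in the interior of $L$, so restriction gives an $A$-algebra homomorphism $R\to\O(K)\subset F'$, and Proposition \ref{prp:correctable}(a) applies.  In case (b), let $L$ be a complex space with one point and $A\to\O(L)=\C$ be the residue map.  Then $R=\C$, and Proposition \ref{prp:correctable}(b) applies.

The \textbf{proof of the claim} has three steps.
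\begin{enumerate}
\item  Solve \eqref{eq:approximate} holomorphically, without errors, on a large polydisc in an affine chart.
\item  Truncate the solutions to obtain an approximate zero with small errors.
\item  Correct it by the contraction principle.
\end{enumerate}
Let $C$ be the constant in Lemma \ref{lem:division}.  Before making any other choice, we fix a number
\[ r>C^{4(d+2)}. \]

Let $P_1,\ldots,P_l$ be homogeneous generators of $J$.  Condition \eqref{eq:balanced} is expressed by finitely many polynomial identities.  Choose a Stein open neighbourhood $U$ of $L$ on which the coefficients of the $P_j$ and of these identities are holomorphic and the identities hold.  Choose a Stein open set $U'$ with $L\subset U'\Subset U$.

Fix $\gamma\in\Lambda$ and let $i=i(\gamma)$.  Until further notice we set $T_i=1$ and use the other variables as coordinates on $\C^{N-1}$.  Consider the reduced Stein space
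\[ X=\{(z,T)\in U\times\C^{N-1}:P_1(z,T)=\cdots=P_l(z,T)=0\}. \]
By \eqref{eq:balanced}, no $d+1$ of the functions $T_j$ have a common zero on $X$.  Also by \eqref{eq:balanced}, for each $z\in U$, the projective variety defined by the $P_j(z,\cdot)$ misses a linear subspace of codimension $d+1$, so it has dimension at most $d$.  Hence $\dim X\leq 2d$.  Let $\Omega$ be the product of $U'$ and the open polydisc of radius $3r$ about the origin in $\C^{N-1}$.  Then $X'=X\cap\Omega$ is a relatively compact Stein open subset of $X$.

Divide the block of $\gamma$ into two halves, and each half into $4d+1$ sets of $d+1$ indices.  By Theorem \ref{thm:oka}, there are holomorphic vectors $x'$ and $x''$ on $X'$, one supported in each half, with $Q(x')=Q(x'')=1$.  Extend them holomorphically to $\Omega$, keeping their supports.  On the possibly nonreduced subspace of $\Omega$ defined by $P_1,\ldots,P_l$, the function $Q(x')-1$ is locally nilpotent, so the binomial series defines $Q(x')^{-1/2}$ there.  Extend this function to $\Omega$ and multiply $x'$ by it; do the same for $x''$.  Then $Q(x')-1$ and $Q(x'')-1$ are sections of the ideal sheaf generated by the $P_j$.  Put
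\[ \tilde w=x'+\sqrt{-1}\,x'',\qquad \tilde y=\tfrac14\big(x'-\sqrt{-1}\,x''\big). \]
By Cartan's Theorem B, there are $b_j,b_j'\in\O(\Omega)$ such that
\begin{equation}  \label{eq:exact}
Q(\tilde w)=\sum_j b_jP_j,\qquad Q(\tilde w,\tilde y)=1+\sum_j b_j'P_j.
\end{equation}
This completes the first step.

For the second step, expand $g\in\O(\Omega)$ in a power series in the coordinates of $\C^{N-1}$, with coefficients $g_\nu\in\O(U')$.  By Cauchy's estimates on the polydisc of radius $2r$,
\[ \lVert g\rVert_r=\sum_\nu r^{\lvert\nu\rvert}\sup_L\lvert g_\nu\rvert \]
is finite.  This seminorm is submultiplicative.  Let $g^{[k]}$ be the sum of the terms of degree at most $k$, so $\lVert g^{[k]}\rVert_r\leq\lVert g\rVert_r$.  Take $k$ larger than $d+\rho$ and the degrees of the $P_j$, and set
\begin{align*}
\alpha&=Q(\tilde w^{[k]})-\sum_j b_j^{[k]}P_j,\\
\beta&=Q(\tilde w^{[k]},\tilde y^{[k]})-1-\sum_j (b_j')^{[k]}P_j.
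\end{align*}
These are polynomials of degree at most $2k+1$, and $\lVert\alpha\rVert_r$ and $\lVert\beta\rVert_r$ are bounded independently of $k$.  By \eqref{eq:exact}, they have no terms of degree at most $k$.  Hence $\lVert\alpha\rVert\leq r^{-k}\lVert\alpha\rVert_r$, and likewise for $\beta$.

Now restore the variable $T_i$.  Let $w_\gamma$ and $y_\gamma$ be the homogenisations of $\tilde w^{[k]}$ and $\tilde y^{[k]}$ to degree $k$, and let $\alpha_\gamma$ and $\beta_\gamma$ be those of $\alpha$ and $\beta$ to degree $2k+1$.  They satisfy \eqref{eq:approximate}, and homogenisation does not change norms.  Doing this for each $\gamma$, we obtain, for every large $k$, an approximate zero of degree $k$ over $R$ with
\[ \lVert y_\gamma\rVert\leq c,\qquad \sum_\gamma\big(\lVert\alpha_\gamma\rVert+\lVert\beta_\gamma\rVert\big)\leq\eta:=c\,r^{-k}, \]
where $c>0$ does not depend on $k$.

For the third step, let $\theta=C^{2e+1}$.  Clearly $\lVert\Psi(0)\rVert\leq\eta$.  Lemma \ref{lem:division} gives $\lVert y(f)\rVert\leq c\,\theta\lVert f\rVert$.  If $\lVert f\rVert\leq 2\eta$, then the operator norm of $\Psi'(f)$ is therefore at most
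\[ \theta\eta+2c^2\theta^2\lVert f\rVert\leq(1+4c^2)\,\theta^2\eta=(1+4c^2)\,c\,C^2\big(C^{4(d+2)}/r\big)^k. \]
By the choice of $r$, this is at most $\tfrac12$ when $k$ is large.  Then $-\Psi$ is a contraction of the closed ball of radius $2\eta$ in $R[T]_{2e+1}$ into itself.  Its fixed point $f$ satisfies $f+\Psi(f)=0$, and $\id+\Psi'(f)$ is invertible.  This proves the claim and Theorem \ref{thm:main}.

\begin{remark}
The first step uses only $O(d^2)$ variables in each block, far fewer than the $2^d+1$ that an algebraic zero requires in general.  The exponential growth in Theorem \ref{thm:main} has two sources: the factor $4^d$ is the number of blocks needed for Lemma \ref{lem:division}, and the factor $2^d$ comes from Theorem \ref{thm:balanced}.
\end{remark}

\subsection{Proof of the Oka principle for quadric bundles (Theorem \ref{thm:oka})}
The main point is to glue two local sections.  As in \cite{KLS}, we compare them by a section of a bundle of groups and split the cocycle that arises.  Here the cocycle comes with a holomorphic homotopy to the identity, so it can be split by the standard device of integrating a linear differential equation.

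\begin{lemma}   \label{lem:gluing}
Let a reduced Stein space $W$ be the union of open sets $W'$ and $W''$.  Let $\lambda$ and $\mu$ be diagonal forms over $\O(W)$.  If $\lambda$ represents $1$ over $\O(W')$ and $\mu$ represents $1$ over $\O(W'')$, then $\lambda\perp\mu$ represents $1$ over $\O(W)$.
\end{lemma}

\begin{proof}
Let $D$ be the diagonal matrix of $\lambda\perp\mu$; it need not be invertible.  The two representations give holomorphic column vectors $x$ on $W'$ and $y$ on $W''$ with $x^\top Dx=1$ and $y^\top Dy=1$.  On $W'\cap W''$, we have $x^\top Dy=0$.  There the skew-symmetric matrix
\[ \xi=\tfrac\pi2\,(yx^\top-xy^\top) \]
satisfies $\xi Dx=\tfrac\pi2y$ and $\xi Dy=-\tfrac\pi2x$.  Thus $g(t)=\exp(t\xi D)$, $t\in\C$, satisfies
\[ g(t)^\top Dg(t)=D,\qquad g(1)x=y. \]

Over $W'\times\C$ and $W''\times\C$, take the trivial vector bundles whose fibre is the space of skew-symmetric matrices, and glue them by $\zeta\mapsto g^{-1}\zeta(g^{-1})^\top$.  The first cohomology group of the resulting bundle on $W\times\C$ vanishes by Cartan's Theorem B.  By the Mayer-Vietoris sequence, there are holomorphic skew-symmetric matrices $\xi'$ on $W'\times\C$ and $\xi''$ on $W''\times\C$ with
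\[ \xi'-g^{-1}\xi''(g^{-1})^\top=\xi. \]
Let $g'$ and $g''$ be the solutions of
\[ \partial_tg'=g'\xi'D,\qquad \partial_tg''=g''\xi''D,\qquad g'(0)=g''(0)=\id. \]
The equations are linear, so $g'$ and $g''$ are holomorphic on all of $W'\times\C$ and $W''\times\C$, respectively.  Both $(g')^\top Dg'$ and $D$ solve the equation $\partial_tG=G\xi'D-D\xi'G$ with $G(0)=D$.  Hence $g'$ preserves $\lambda\perp\mu$, and so does $g''$.

On the intersection, using $Dg=(g^{-1})^\top D$, we find that
\[ \partial_t(g''g)=g''g\,\big(g^{-1}\xi''(g^{-1})^\top+\xi\big)D=g''g\,\xi'D. \]
By uniqueness, $g'=g''g$.  Therefore $g'(1)x$ and $g''(1)y$ agree on $W'\cap W''$, and together they give the required vector on $W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:oka}]
Consider the real-analytic set of tuples $(z,y_1,\ldots,y_{2l+1})$, where $z\in X$ and the $y_j$ are constant vectors such that all the functions $\lambda_j(y_j)$ are real at $z$.  At each $z$, every $\lambda_j$ is a nonzero complex quadratic form, so the fibre over $z$ has real codimension $2l+1$.  As $X$ has real dimension at most $2l$, this set has smaller dimension than the space of tuples $(y_1,\ldots,y_{2l+1})$, and it does not project onto that space.  We can therefore choose the $y_j$ so that the functions $f_j=\lambda_j(y_j)$ are nowhere all real.

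For $\epsilon>0$ and $0\leq k\leq 2l+1$, the open set
\[ W_k=\{z\in X':\lvert\Imag f_j(z)\rvert<\epsilon\textrm{ for }j=1,\ldots,k\} \]
is Stein.  We have $W_0=X'$, and we take $\epsilon$ so small that $W_{2l+1}$ is empty.  Now
\[ W_{k-1}=W_k\cup\{z\in W_{k-1}:\Imag f_k(z)\neq 0\}. \]
On the second set, $f_k$ has a holomorphic square root, and $\lambda_k(y_k/\sqrt{f_k})=1$.  By Lemma \ref{lem:gluing} and descending induction on $k$, the form $\lambda_k\perp\cdots\perp\lambda_{2l+1}$ represents $1$ over $\O(W_{k-1})$.  The case $k=1$ is the theorem.
\end{proof}

\subsection{Proof of the general position theorem (Theorem \ref{thm:balanced})}
Let $A$, $F$, and $d$ be as in Section \ref{sec:preliminaries}.  Let $\V$ be the set of valuations of $F$, up to equivalence, that are nonnegative on $A$.  They may have any rank, and the trivial valuation is included.  A subset of $\V$ is \textit{constructible} if it is a finite Boolean combination of sets $\{v:v(f)\geq 0\}$, $f\in F$.  Every cover of a constructible set by constructible sets has a finite subcover, because the valuation rings containing $A$ form a closed subset of the compact space $\{0,1\}^F$.  By Abhyankar's inequality \cite{Abhyankar}, the value group $\Gamma_v$ of $v\in\V$ has rational rank at most $d$.  Hence
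\begin{equation}  \label{eq:abhyankar}
\dim_{\F_2}\Gamma_v/2\Gamma_v\leq d.
\end{equation}

For a nonzero finitely generated $A$-submodule $I$ of $F$, let $v(I)$ be the least value of $v$ on $I$.  Let $\G$ be the group of functions $v\mapsto v(I)-v(I')\in\Gamma_v$ on $\V$, where $I$ and $I'$ are such submodules.  It is closed under taking minima and maxima, since $v(I+I')=\min\{v(I),v(I')\}$ and we can pass to common denominators.  Consequently, each coset of $2\G$ in $\G$ is closed under minima, maxima, and absolute values.  An inequality between two elements of $\G$ defines a constructible set.  For $c\in F^\times$, we write $[c]\in\G$ for the function $v\mapsto v(c)$.

At a single valuation, the next proposition is just the pigeonhole principle applied to \eqref{eq:abhyankar}.  The point is to treat all valuations at once.

\begin{proposition}   \label{prp:pigeonhole}
Let $c_1,\ldots,c_M\in F^\times$.  There are nonzero finitely generated $A$-submodules $I_1,\ldots,I_M$ of $F$ such that for every $v\in\V$, the minimum of $v(c_jI_j^2)$ is attained by at least $M/2^d$ indices $j$.
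\end{proposition}

\begin{proof}
By a \textit{family}, we mean functions $\phi_j\in[c_j]+2\G$, $j=1,\ldots,M$.  An index $j$ is \textit{minimal} at $v$ if $\phi_j(v)=\min_i\phi_i(v)$.  It suffices to find a family with at least $M/2^d$ minimal indices at each $v$.  Indeed, after adding a common element of $2\G$, the $\phi_j$ have the form $v\mapsto v(c_jI_j^2)$.

For $\epsilon\in\F_2^M$, let $c^\epsilon$ be the product of the $c_j$ with $\epsilon_j=1$.  We first construct nonnegative functions $\delta_\epsilon\in[c^\epsilon]+2\G$ such that for every $v$, the set
\[ H_v=\{\epsilon\in\F_2^M:\delta_\epsilon(v)=0\} \]
is a linear subspace of codimension at most $d$.  For a given $v$, the vectors $\epsilon$ such that $v(c^\epsilon f^2)=0$ for some $f\in F^\times$ form a subspace of codimension at most $d$ by \eqref{eq:abhyankar}.  The finitely many equations that witness this define a constructible set containing $v$.  Hence there is a nonempty finite set $\Sigma\subset F^\times$ such that, with
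\[ \delta_\epsilon'=\min_{f\in\Sigma}\,\big\lvert[c^\epsilon f^2]\big\rvert, \]
the set $\{\epsilon:\delta'_\epsilon(v)=0\}$ contains a subspace of codimension at most $d$ for every $v$.  Let $\delta_\epsilon$ be the minimum of $\sum_{\epsilon'\in E}\delta'_{\epsilon'}$ over all subsets $E\subset\F_2^M$ whose sum is $\epsilon$.  Then $H_v$ is the span of $\{\epsilon:\delta'_\epsilon(v)=0\}$, as required.

Let $b_1,\ldots,b_M$ be the standard basis of $\F_2^M$.  A subspace $H$ divides the indices into \textit{$H$-classes}, with $i$ and $j$ in the same class when $b_i+b_j\in H$.  We call an $H$-class \textit{large} if it has at least $M/2^{\codim H}$ elements.  If $H\subset H'$, then each $H'$-class is a union of at most $2^{\dim H'/H}$ $H$-classes, so
\begin{equation}  \label{eq:large}
\textrm{every large $H'$-class contains a large $H$-class.}
\end{equation}

To \textit{saturate} a family is to replace each $\phi_j$ by $\min_i(\phi_i+\delta_{b_i+b_j})$.  The result is again a family, with the same pointwise minimum.  If $i$ was minimal at $v$, then its whole $H_v$-class is minimal at $v$ after saturation.

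We show by induction on $k=0,\ldots,d$ that there is a family with the following property: if $\codim H_v\leq k$, then some large $H_v$-class consists of indices that are minimal at $v$.  The case $k=d$ proves the proposition.  For $k=0$, saturate the family $[c_1],\ldots,[c_M]$.

Let $k\geq 1$, and suppose that the family $(\phi_j)$ has the property for $k-1$.  For each subspace $H$ of codimension $k$, put
\[ \psi_H=\min_{\epsilon\notin H}\delta_\epsilon\geq 0. \]
Then $\psi_H(v)>0$ if and only if $H_v\subset H$.  When $\codim H_v\leq k$, this means that $H_v=H$.  Let $S_H$ be the union of the large $H$-classes.  We assert that there is a positive integer $\ell$ such that
\begin{equation}  \label{eq:uniform}
\min_{j\in S_H}\phi_j(v)-2\ell\,\psi_H(v)\leq\min_i\phi_i(v)\qquad\textrm{whenever }H_v=H.
\end{equation}
The set $\{v:H_v=H\}$ is constructible, and the inequality defines a constructible set that increases with $\ell$.  So it suffices to find $\ell$ for each $v$ separately.

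Let $\Delta$ be the convex subgroup of $\Gamma_v$ generated by $\psi_H(v)$, and let $v'\in\V$ be the composition of $v$ with the projection $\Gamma_v\to\Gamma_v/\Delta$.  For every $\chi\in\G$, the value $\chi(v')$ is the image of $\chi(v)$.  Thus $H_{v'}\supset H$, and the inclusion is strict because $\psi_H(v')=0$.  By the induction hypothesis and \eqref{eq:large}, some $j\in S_H$ is minimal at $v'$.  This means that $\phi_j(v)-\min_i\phi_i(v)\in\Delta$, so this difference is at most $2\ell\,\psi_H(v)$ for some $\ell$.  Our assertion follows.

Take one $\ell$ for all $H$ of codimension $k$, and replace $\phi_j$ by
\[ \phi_j-2\ell\sum_{H:\ j\in S_H}\psi_H. \]
Nothing changes at $v$ if $\codim H_v<k$.  If $H_v=H$ has codimension $k$, then $\phi_j(v)$ decreases by $2\ell\,\psi_H(v)$ for $j\in S_H$ and is unchanged otherwise.  By \eqref{eq:uniform}, some $j\in S_H$ is then minimal at $v$.  Saturating the new family completes the induction.
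\end{proof}

A \textit{model} is an integral projective $A$-scheme $Z$ with function field $F$.  It has dimension at most $d$, and each of its points is the centre of some $v\in\V$.  The closure of the graph of a rational map from $Z$ to a projective $A$-scheme is a model dominating $Z$.  By passing to such a model, we can make a given nonzero finitely generated $A$-submodule of $F$ generate an invertible sheaf.  Using a Grassmann bundle, we can also make a given subspace of the generic fibre of a vector bundle extend to a subbundle.

We shall choose sections by means of the following observation.  Let $\O(1)$ be ample on $Z$.  Let $E$ be a vector bundle on $Z$ with a quadratic form $q$ that takes values in a line bundle and is nonzero on every fibre.
\begin{enumerate}
\item[$(*)$]  Given finitely many irreducible closed subsets of $Z$, for every sufficiently large $e$ there is a section $x$ of $E(e)$ such that $q(x)$ vanishes identically on none of them.
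\end{enumerate}
To see this, choose a closed point in each subset.  By Serre's vanishing theorem, the values of $x$ at these points can be prescribed when $e$ is large.

\begin{proof}[Proof of Theorem \ref{thm:balanced}]
Let $q=\langle c_1,\ldots,c_M\rangle$ with $M=2^{d+1}(d+1)N$.  Take $I_1,\ldots,I_M$ as in Proposition \ref{prp:pigeonhole}, and let $I=\sum c_jI_j^2$.  On a suitable model $Z$, the sheaves $I_j\O_Z$ and $\L=I\O_Z$ are invertible.  Then $q$ defines an $\L$-valued quadratic form on the vector bundle $E=\bigoplus I_j\O_Z$, whose generic fibre is $F^M$.  Its rank at the centre of $v$ is the number of indices $j$ with $v(c_jI_j^2)=v(I)$.  So its rank is at least $2(d+1)N$ at every point.  This remains true after pullback to a dominating model, and we keep the same notation when passing to one.

We first construct mutually orthogonal subspaces $V_1,\ldots,V_N$ of $F^M$ of dimension at most $d+1$, which extend to subbundles $E_1,\ldots,E_N$ such that $q$ is nonzero on every fibre of each $E_i$.  Suppose that $V_1,\ldots,V_{i-1}$ have been found.  We may assume that the orthogonal complement of their sum extends to a subbundle $E'$ of $E$.  Its corank is at most $(d+1)(N-1)$.  Restriction to a hyperplane lowers the rank of a quadratic form by at most $2$, so $q$ is nonzero on every fibre of $E'$.

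Using $(*)$, choose sections $y_0,\ldots,y_d$ of twists of $E'$ one after the other, so that $q(y_j)$ vanishes identically on no irreducible component of the common zero set of $q(y_0),\ldots,q(y_{j-1})$.  Since $\dim Z\leq d$, the sections $q(y_0),\ldots,q(y_d)$ have no common zero.  Let $V_i$ be the subspace spanned by the $y_j$ at the generic point, and pass to a model on which it extends to a subbundle $E_i$.  The pullbacks of the $y_j$ are sections of $E_i$ twisted by line bundles, so $q$ is nonzero on every fibre of $E_i$.  This completes the construction.

Now fix the model $Z$ and an ample sheaf $\O(1)$.  Using $(*)$ again, choose successively sections $x_1,\ldots,x_N$ of twists $E_1(e_1),\ldots,E_N(e_N)$, and then sections $\sigma_1,\ldots,\sigma_N$ of $\O(p_1),\ldots,\O(p_N)$, where the $p_i$ are distinct large primes.  We require that no member of the list
\[ q(x_1),\ldots,q(x_N),\sigma_1,\ldots,\sigma_N \]
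vanish identically on $Z$, or on an irreducible component of the common zero set of any collection of earlier members.  Then no $d+1$ members have a common zero.

By the Chinese remainder theorem, there are positive integers $e$ and $k_i$ with $e=e_i+k_ip_i$ for all $i$.  The sections $q(\sigma_i^{k_i}x_i)$ all belong to the line bundle $\L(2e)$, and no $d+1$ of them have a common zero.  Trivialising $\O(1)$ at the generic point, we view them as elements $a_1,\ldots,a_N$ of $F^\times$.  They are the values of $q$ at mutually orthogonal vectors, so $\langle a_1,\ldots,a_N\rangle$ is a subform of $q$.  The sections define a proper morphism $Z\to\mathbb P_A^{N-1}$, whose image is the closure $Y$ of $[a_1:\cdots:a_N]$.  Hence at most $d$ coordinates vanish at any point of $Y$, and the subform is balanced.
\end{proof}

\section{Other residue fields}   \label{sec:henselian}

\noindent
In case (b) of Theorem \ref{thm:main}, the residue field mattered only because we applied the Oka principle to the affine charts of the closed fibre.  For other residue fields, the following lemma takes the place of Theorem \ref{thm:oka}.  Induction on dimension of this kind goes back to Mah\'e's work on sums of squares in rings \cite{Mahe}.

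\begin{lemma}   \label{lem:algebraic}
Let $B$ be a noetherian ring of dimension at most $l$, and let $\lambda_0,\ldots,\lambda_l$ be diagonal forms over $B$.  Suppose that for each $j$ and each prime ideal $\mathfrak p$, the coefficients of $\lambda_j$ outside $\mathfrak p$ define an isotropic form over the residue field of $\mathfrak p$.  Then $\lambda_0\perp\cdots\perp\lambda_l$ represents every element of $B$.
\end{lemma}

\begin{proof}
We use induction on $l$, starting with the zero ring and the empty sum for $l=-1$.  Let $\Sigma$ be the complement of the union of the minimal primes of $B$.  Then $\Sigma^{-1}B$ is a finite product of artinian local rings.  Over each residue field of this ring, $\lambda_0$ has a zero at which its gradient does not vanish.  By Hensel's lemma, there are vectors $w$ and $y'$ over $\Sigma^{-1}B$ with $\lambda_0(w)=0$ and $\lambda_0(w,y')=1$.  The vector $y=y'-\lambda_0(y')w$ satisfies $\lambda_0(y)=0$ and $\lambda_0(w,y)=1$.

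Clearing denominators, we obtain vectors $w$ and $y$ over $B$ with $\lambda_0(w)=\lambda_0(y)=0$ and $\lambda_0(w,y)=t\in\Sigma$.  Since $\lambda_0(w+by)=bt$ for all $b\in B$, the form $\lambda_0$ represents every element of $tB$.  The ring $B/tB$ has dimension at most $l-1$, so by induction, $\lambda_1\perp\cdots\perp\lambda_l$ represents every element of $B$ modulo $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:henselian}]
We use blocks of size $2(d+1)(s+d+1)$, so $N=2(d+1)(s+d+1)\lvert\Lambda\rvert$ and
\[ 2^{d+1}(d+1)N\leq(4d+4)^2\,8^d\,(s+d+1). \]
By Theorem \ref{thm:balanced}, it suffices to show that a balanced form $\langle a_1,\ldots,a_N\rangle$ is isotropic.

Fix $\gamma\in\Lambda$ and let $i=i(\gamma)$.  The ring $B=A[T]/(J,\ga,T_i-1)$ defines a closed subscheme of an affine chart of $Y$, so $\dim B\leq d$.  Each of its residue fields is a finitely generated extension of transcendence degree at most $d$ of a residue field of $A/\ga$, and thus has $u$-invariant at most $s$.

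Divide the block of $\gamma$ into two halves, and each half into $d+1$ sets of $s+d+1$ indices.  A prime ideal of $B$ contains at most $d$ of the $T_j$.  Each set therefore gives a form with at least $s+1$ coefficients outside that prime, and these define an isotropic form over the residue field.  By Lemma \ref{lem:algebraic}, there are vectors $x'$ and $x''$ over $B$, one supported in each half, with $Q(x')=1$ and $Q(x'')=-1$.  Then $\tilde w=x'+x''$ and $\tilde y=\tfrac14(x'-x'')$ satisfy $Q(\tilde w)=0$ and $Q(\tilde w,\tilde y)=1$.

Lift $\tilde w$ and $\tilde y$ to polynomial vectors over $A/\ga$ and homogenise them to a sufficiently large degree $k$, the same for all $\gamma$.  This gives an approximate zero over $A/\ga$ with $\alpha_\gamma=\beta_\gamma=0$.  It is correctable with $f=0$, and Proposition \ref{prp:correctable}(b) completes the proof.
\end{proof}

For a local ring $A$ with maximal ideal $\ga$ and residue field $k$ of characteristic different from $2$, we may take $s=2^d$ if $k$ is algebraically closed and $s=2^{d+1}$ if $k$ is finite \cite{Lang}.  If $k$ is a $p$-adic field, we may take $s=2^{d+2}$ \cite{Leep}.  Thus $k((x_1,\ldots,x_n))$ has finite $u$-invariant for all these fields $k$.  For odd $p$, so does the fraction field of $\Z_p[[x_1,\ldots,x_n]]$.  Taking $A$ to be the $p$-adic completion of $\Z_p[x_1,\ldots,x_n]$ and $\ga=pA$, we reach the same conclusion for the field of meromorphic functions on the closed $p$-adic unit polydisc.

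We expect that $u(F)\leq 2^d$ in Theorem \ref{thm:main}.  Our method does not give this, since both Theorem \ref{thm:balanced} and Lemma \ref{lem:division} cost an exponential factor.  In particular, whether $u(\C((x_1,\ldots,x_n)))$ equals $2^n$ for $n\geq 3$ is not decided here.

\end{document}
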